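# Wild algebras are controlled wild and have undecidable module theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ringel's conjecture that every wild algebra is controlled wild. One indecomposable module suffices as control class, and the result holds over every perfect field. Over an arbitrary field, we prove Prest's conjecture that the theory of modules over a wild algebra is undecidable. The theory of its finite-dimensional modules is undecidable as well.

## 1. Introduction

Throughout, $k$ is a field with algebraic closure $\Omega$, and $A$ is a finitely generated $k$-algebra, for instance a finite-dimensional one. We put $A_L=L\otimes_kA$ for a field extension $L/k$. Modules are left modules and maps are written on the left. We write $[C](M,M')$ for the homomorphisms $M\to M'$ that factor through a direct sum of copies of $C$.

We call $A$ *wild* if there are a finite extension $K/k$ and an $A$–$K\langle x,y\rangle$-bimodule $T$, with $k$ acting centrally and free of finite rank on the right, such that $T\otimes_{K\langle x,y\rangle}-$ preserves indecomposability and reflects isomorphism classes of finite-dimensional modules. Taking $K=k$ gives the usual definition.

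This definition says nothing about homomorphisms. For $k=\Omega$, the algebra is *controlled wild* [Ha] if there are a faithful exact functor $F$ from finite-dimensional $k\langle x,y\rangle$-modules to finite-dimensional $A$-modules, and a class $\mathcal C$ of finite-dimensional $A$-modules, with the following property. Each $\operatorname{Hom}_A(FX,FY)$ is the direct sum of $F\operatorname{Hom}(X,Y)$ and the maps factoring through $\operatorname{add}\mathcal C$, and the latter maps are radical. If $\mathcal C$ can be taken finite, $A$ is *finitely controlled wild*.

We settle two conjectures on finite-dimensional algebras.

* **Ringel** [R2, Problem 10]: every wild algebra is controlled wild.
* **Prest** [P1, p. 350]: every wild algebra has an undecidable first-order theory of modules.

### Previous results

Han [Ha] proved Ringel's conjecture for several classes, including local algebras and algebras with radical square zero. In 2007 Drozd announced a proof over algebraically closed fields, with finite control. Both [R3] and [Ec] report it as unpublished, and I know of no later publication.

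Building on Baur's method [Ba], Prest proved his conjecture for strictly wild algebras [P2]. Gregory and Prest [GP] proved it for finitely controlled wild algebras over algebraically closed fields. Lambert [La] treated a reformulation in cartesian logic, without claiming the original conjecture.

Superdecomposable pure-injective modules were known to exist over *countable* wild algebras [GP]. Recently Enomoto [En] embedded Kronecker modules of arbitrary dimension, without simple injective summands, into the modules of any representation-infinite algebra over $\Omega$. Those embeddings come with nilpotence bounds but not with a control class.

### New results

Let $\mu(d)$ be the number of parameters of $d$-dimensional $A_\Omega$-modules, as defined in §3.

**Theorem A.** *Let $k$ be perfect. The following are equivalent.*

1. *$A$ is wild.*
2. *$A_\Omega$ is wild.*
3. *$\mu(d)/d$ is not bounded above.*
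4. *There are a finite extension $K/k$, an $A$–$S$-bimodule $T$ free of finite positive rank over $S=K\langle x,y\rangle$, an indecomposable finite-dimensional $A$-module $C$ and an integer $m$ with the following property. For $F=T\otimes_S-$ and all $S$-modules $X,Y$ of arbitrary dimension,*
$$\operatorname{Hom}_A(FX,FY)=F\operatorname{Hom}_S(X,Y)\oplus[C](FX,FY),$$
*and any composite of $m$ maps in $[C]$ between modules in the image of $F$ is zero.*

For $k=\Omega$ this proves Ringel's conjecture. The control class cannot in general be smaller: over a wild local finite-dimensional algebra the only brick is the simple module, so there is no full embedding.

For a division algebra $D$, let $\mathcal R_n(D)$ be the category of right $D$-vector spaces $X$ with $D$-linear operators $x_1,\dots,x_n$.

**Theorem B.** *Let $k$ be any field, let $A$ be wild, and let $n\ge1$. There are a finite-dimensional division $k$-algebra $D$, a finite-dimensional $A$-module $C$ and elements $c_0,\dots,c_n\in C$ as follows. Every $X\in\mathcal R_n(D)$ is a $k$-subspace of an $A$-module $M_X$, finite-dimensional if $X$ is, such that:*

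1. *restriction gives a surjection $\operatorname{Hom}_A(M_X,M_Y)\to\operatorname{Hom}_{\mathcal R_n(D)}(X,Y)$ with kernel $[C](M_X,M_Y)$;*
2. $\{(fc_0,\dots,fc_n): f\in\operatorname{Hom}_A(C,M_X)\}=\{(v,x_1v,\dots,x_nv):v\in X\}$.

**Theorem C.** *Let $A$ be wild over any field. Then the theory of all $A$-modules and the theory of finite-dimensional $A$-modules are both undecidable.*

The proof uses sentences involving only a fixed finite subset of $A$. So the result does not depend on how $A$ is effectively presented.

**Corollary D.** *Let $A$ be wild.*

1. *If $k$ is perfect, of any cardinality, then $A$ has a nonzero superdecomposable pure-injective module.*
2. *If $k=\Omega$ and $\dim_kA<\infty$, then $A$ is not of amenable representation type, and every projective variety is an Auslander variety for $A$.*

Part 2 gives one direction of Elek's conjecture that amenable means tame [El]. We do not address the converse of Theorem C, and over imperfect fields we do not claim that $X\mapsto M_X$ is a functor.

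### Method

The key idea comes from Chen, Chen, Wen and Xia [CCWX, §2]. They compare the deformations of an indecomposable module $M$ with those of the proper submodule $W$ generated by the images of its radical endomorphisms. Assuming $M\cong\tau M$, they use Auslander–Reiten duality to show that few deformations of $M$ leave $W$ constant. Induction then gives a linear bound on the number of parameters.

We drop the assumption on $\tau$ and run this induction backwards. A wild algebra has quadratically many parameters, so some $M$ has many deformations that leave $W$ constant (§§3–4). Such deformations produce a control module (§2).

## 2. Frames

For $\eta\in\operatorname{Ext}^1_A(P,Q)$, write $f\eta$ for a pushout and $\eta g$ for a pullback. If $0\to Q\xrightarrow{\iota}M\xrightarrow{\pi}P\to0$ represents $\eta$, then $f$ extends along $\iota$ if and only if $f\eta=0$, and $g$ lifts along $\pi$ if and only if $\eta g=0$. Maps $\alpha:Q\to Q'$ and $\beta:P\to P'$ are the ends of a morphism of extensions $\eta\to\eta'$ if and only if $\alpha\eta=\eta'\beta$.

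We identify $\operatorname{Ext}^1_A(P,Q)$ with the derivations $A\to\operatorname{Hom}_k(P,Q)$ modulo inner ones. Since $A$ is finitely generated, $\operatorname{Ext}^1_A(P,-)$ commutes with direct sums when $\dim_kP<\infty$.

A map $f:P\to Q$ of finite-dimensional modules is *radical* if $gf\in\operatorname{rad}\operatorname{End}(P)$ for all $g:Q\to P$. The radical maps form an ideal. If $Q$ is indecomposable and $\dim P<\dim Q$, every map $P\to Q$ is radical.

**Definition 2.1.** Let $N$ be a finite-dimensional indecomposable module. Put $E=\operatorname{End}_A(N)$, $J=\operatorname{rad}E$ and $D=E/J$. Let $u:W\hookrightarrow N$ be a proper submodule containing $JN$. For $n\ge1$, an *$n$-frame* consists of such $N,W$ and classes $\xi_0,\dots,\xi_n\in\operatorname{Ext}^1_A(N,N)$ satisfying:

* **(F1)** $f\xi_i=\xi_if$ for all $f\in E$.
* **(F2)** $\xi_iu=0$, and $g\xi_i=0$ for all $g\in\operatorname{Hom}_A(N,W)$.
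* **(F3)** If $\sum_i f_i\xi_i=0$ with $f_i\in E$, then all $f_i\in J$.

Fix an $n$-frame for the rest of this section. We have $J=u\operatorname{Hom}_A(N,W)$. So $J$ kills the $\xi_i$ on both sides, and (F3) says that they are linearly independent over $D$. Choose $0\ne z\in N$ with $Jz=0$. Then $Ez\cong D$, and

$$\text{every homomorphism }N\to W\text{ kills }z.\tag{2.1}$$

### 2.1. Modules attached to a frame

We adapt Ringel's construction of modules from extensions of bricks [R1]. A *datum* $\mathbf x$ is a tuple of linear maps $x_0,\dots,x_n:P\to X$ of right $D$-spaces with $\bigcap_i\ker x_i=0$.

Choose bases of $P$ and $X$. Write $N_X$ and $W_X$ for the direct sums of copies of $N$ and $W$ indexed by the basis of $X$, and similarly for $P$. Homomorphisms and extension classes between such sums are column-finite matrices. A bar denotes reduction of a matrix over $E$ modulo $J$.

The matrix $\eta=\sum_i x_i\xi_i$ defines an extension
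$$0\to N_X\xrightarrow{\iota}M(\mathbf x)\xrightarrow{\pi}N_P\to0 .$$
By (F2), the inclusion $u:W_P\to N_P$ lifts to a map $\sigma:W_P\to M(\mathbf x)$. We regard $X$ as a $k$-subspace of $M(\mathbf x)$ by sending the coordinate vector $(\bar f_p)_p$ to $\iota((f_pz)_p)$.

**Lemma 2.2.** *Let $\mathbf x,\mathbf x'$ be data, and fix any lift $\sigma'$ for $\mathbf x'$.*

1. *Every homomorphism $f:M(\mathbf x)\to M(\mathbf x')$ restricts to a $D$-linear map $\bar\alpha:X\to X'$. There is a unique $D$-linear $\bar\beta:P\to P'$ with $\bar\alpha x_i=x_i'\bar\beta$ for all $i$.*
2. *Every pair $(\bar\alpha,\bar\beta)$ satisfying these equations arises in this way.*
3. *If $f(X)=0$, then $f=\iota'h_1+\sigma'h_2$ for some homomorphisms $h_1,h_2$.*

*Proof.* Put $g=\pi'f\iota:N_X\to N_{P'}$. It lifts along $\pi'$, so (F1) gives
$$0=\eta'g=\sum_i(x_i'\bar g)\xi_i .$$
By (F3), $x_i'\bar g=0$ for all $i$, and hence $\bar g=0$. Thus $g=ug'$ for some $g':N_X\to W_{P'}$. By (F2) we have $g'\eta=0$, so $g'=h\iota$ for some $h:M(\mathbf x)\to W_{P'}$.

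Now $\pi'(f-\sigma'h)\iota=0$. Therefore $f-\sigma'h$ is a morphism of extensions, with ends $\alpha:N_X\to N_{X'}$ and $\beta:N_P\to N_{P'}$. By (F1) and (F3), the equation $\alpha\eta=\eta'\beta$ is equivalent to $\bar\alpha x_i=x_i'\bar\beta$ for all $i$. By (2.1), $h$ kills $X$, so $f$ restricts to $\bar\alpha$. The map $\bar\beta$ is unique because $\bigcap_i\ker x_i'=0$. This proves 1.

For 2, lift $\bar\alpha,\bar\beta$ to column-finite matrices over $E$. They satisfy $\alpha\eta=\eta'\beta$, so they are the ends of a morphism of extensions.

For 3, we have $\bar\alpha=0$ and so $\bar\beta=0$. Then $\pi'f=\beta\pi+uh$ has image in $W_{P'}$, say $\pi'f=uh_2$. Hence $f-\sigma'h_2$ factors through $\iota'$. ∎

For $X\in\mathcal R_n(D)$, let $M_X$ be the module of the datum $(1,x_1,\dots,x_n):X\to X$. Let $C$ be the module of the datum formed by the coordinate inclusions $e_0,\dots,e_n:D\to D^{n+1}$. Denote its maps by $\iota_C,\sigma_C$, and put $c_i=e_i(1)\in C$.

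**Proposition 2.3.** *These objects satisfy assertions 1 and 2 of Theorem B.*

*Proof.* By Lemma 2.2, the restrictions of the maps $C\to M_X$ are exactly the $D$-linear maps with $c_0\mapsto v$ and $c_i\mapsto x_iv$ for $i\ge 1$, where $v=\bar\beta(1)\in X$ is arbitrary. This is assertion 2.

The lemma also gives the surjection in assertion 1. It remains to find its kernel.

For a map $M_X\to C$, the equations with $i=0,1$ read $\bar\alpha=e_0\bar\beta$ and $\bar\alpha x_1=e_1\bar\beta$. The images of $e_0$ and $e_1$ meet in zero, so $\bar\beta=0$ and $\bar\alpha=0$. Hence every map in $[C](M_X,M_Y)$ kills $X$.

Conversely, let $Y$ have operators $y_i$, and lift their matrices to column-finite matrices $\tilde y_i$ over $E$. Let $C_Y$ be the direct sum of copies of $C$ indexed by the basis of $Y$. There is a morphism of extensions $p:C_Y\to M_Y$ with ends
$$(1,\tilde y_1,\dots,\tilde y_n):N_Y^{n+1}\to N_Y,\qquad 1:N_Y\to N_Y .$$
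So $\iota':N_Y\to M_Y$ factors through $p$. For $\sigma'$ we may take the direct sum of the maps $\sigma_C$ followed by $p$. By Lemma 2.2(3), every map $M_X\to M_Y$ that kills $X$ factors through $p$. ∎

### 2.2. Strong frames

One more condition makes the maps in $[C]$ radical.

**Definition 2.4.** Let $W\subseteq M$ and $W'$ be finite-dimensional modules. A derivation $\delta:A\to\operatorname{End}_k(M)$ is *admissible for $(W,W')$* if $\delta(a)W=0$ for all $a$, and for every $g\in\operatorname{Hom}_A(M,W')$ there is a linear map $\dot g:M\to W'$ such that
$$g\,\delta(a)=a\dot g-\dot g a\quad(a\in A),\qquad \dot g|_W:W\to W'\text{ is a radical homomorphism}.$$
A frame is *strong* if each $\xi_i$ is represented by a derivation admissible for $(W,W)$.

Admissible derivations form a linear subspace. The class of a derivation admissible for $(W,W)$ automatically satisfies (F2).

**Lemma 2.5.** *For a strong frame, $C$ is indecomposable. Moreover, there is an $m$ such that any composite of $m$ maps in $[C]$ between modules $M_X$ is zero.*

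*Proof.* Let $\delta_i$ be admissible representatives. Realize $C$ as $N^{n+1}\oplus N$ with
$$a\big((v_i)_i,v\big)=\big((av_i+\delta_i(a)v)_i,\;av\big),$$
and take $\sigma_C(w)=(0,w)$.

*The map $\iota_C$ is radical.* For $h:C\to N$, the map $h\iota_C=(f_0,\dots,f_n)$ extends along $\iota_C$. So $\sum_i f_i\xi_i=0$, and all $f_i$ lie in $J$.

*The map $\sigma_C$ is radical.* A homomorphism $h:C\to W$ has the form $((v_i)_i,v)\mapsto\sum_i g_iv_i+h'v$, where $g_i\in\operatorname{Hom}_A(N,W)$ and $\sum_i g_i\delta_i(a)=ah'-h'a$. Thus $g=h'-\sum_i\dot g_i$ is a homomorphism $N\to W$. Since $u$ is radical, so is $h\sigma_C=gu+\sum_i\dot g_i|_W$.

Let $f\in\operatorname{End}(C)$ be idempotent. By Lemma 2.2(1), it acts on $D^{n+1}$ as a scalar matrix, which must be $0$ or $1$. After replacing $f$ by $1-f$ if necessary, it acts as $0$. By Lemma 2.2(3), $f$ is then radical, so $f=0$. Hence $C$ is indecomposable.

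Any composite $C\to M_X\to C$ kills $c_0\neq 0$, by the proof of Proposition 2.3. It therefore lies in $\operatorname{rad}\operatorname{End}(C)$. A composite of $m$ maps in $[C]$ between modules $M_X$ thus factors through a product of $m-1$ column-finite matrices over $\operatorname{rad}\operatorname{End}(C)$. This product is zero once $m-1$ reaches the nilpotency index of that radical. ∎

## 3. Strong frames over perfect fields

In this section $k$ is perfect, and all modules are finite-dimensional.

### 3.1. Counting parameters

Let $R_d$ be the affine variety of $A_\Omega$-module structures on $\Omega^d$. Write $M_\rho$ for the module at $\rho\in R_d$. By Rosenlicht's theorem [Ro], an action of an algebraic group on a variety has a geometric quotient on a dense invariant open set. By noetherian induction, $R_d$ is a finite disjoint union of locally closed $\mathrm{GL}_d$-stable subvarieties having geometric quotients.

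Let $Q_d$ be the disjoint union of these quotients, and let $q:R_d\to Q_d$ be the resulting map. The points of $Q_d$ are the isomorphism classes of $d$-dimensional modules. Define $\mu(d)=\dim Q_d$.

We use two standard facts. First, sets that are first-order definable in $\Omega$ are constructible. Second, let $Z\to Z'$ be a surjection of constructible sets with constructible graph. Then $\dim Z'\le\dim Z$. If all fibres have dimension at most $c$, then $\dim Z\le\dim Z'+c$, with equality if all have dimension $c$.

**Lemma 3.1.** *If $A$ is wild, with $T$ of rank $r$, then $\mu(rs)\ge s^2$ for all $s\ge1$.*

*Proof.* Embed $K$ in $\Omega$ and put $S=K\langle x,y\rangle$. The simple $\Omega\langle x,y\rangle$-module structures $U$ on $\Omega^s$ form a nonempty open subset of $\Omega^{2s^2}$. The rule $U\mapsto T\otimes_SU$ defines a morphism from this set to $R_{rs}$.

Suppose that $U$ and $U'$ have isomorphic images. Choose a finite extension $K'/K$ over which $U$, $U'$ and this isomorphism are defined, and let $U_0,U_0'$ be the $K'$-forms. Then $T\otimes_SU_0\cong T\otimes_SU_0'$ as $A$-modules, so $U_0\cong U_0'$ as $S$-modules. Now $\Omega\otimes_KU_0$ is a direct sum of Galois conjugates of $U$, and $U'$ is one of its summands. Thus $U'$ is isomorphic to one of the finitely many conjugates of $U$.

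So the fibres of the induced map to $Q_{rs}$ are finite unions of $\mathrm{GL}_s$-orbits. They have dimension at most $s^2$, and the bound follows. ∎

### 3.2. A canonical submodule

To descend from $\Omega$ to $k$, we need a submodule that also absorbs the radical maps from Galois conjugates. The definition is modelled on the preprojective partitions of Auslander and Smalø [AS].

Let $\mathcal I_d$ be the class of indecomposable $A_\Omega$-modules of dimension $d$. For $M\in\mathcal I_d$, let $t_j(M)$ be the sum of the images of all composites $M_j\to\dots\to M_1\to M$ of $j$ non-isomorphisms in $\mathcal I_d$, with $t_0(M)=M$. By the Harada–Sai lemma [ARS, VI.1], such composites vanish for $j\ge2^d-1$. Let $\ell(M)$ be the largest $j$ with $t_j(M)=M$. Define
$$W(M)=\sum\{\operatorname{im}f:\ f:M'\to M\text{ a non-isomorphism},\ M'\in\mathcal I_d,\ \ell(M')=\ell(M)\}.$$

This submodule has the following properties.

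* **(W1)** $W(M)\ne M$, because $W(M)\subseteq t_{\ell(M)+1}(M)$.
* **(W2)** Every homomorphism $g:W(M)\to M$ has image in $W(M)$. Indeed, for $f$ as in the definition, $gf$ is again a non-isomorphism.
* **(W3)** Both $\ell$ and $W(-)$ are compatible with isomorphisms and with conjugation by $\operatorname{Gal}(\Omega/k)$.
* **(W4)** The map $[M]\mapsto[W(M)]$, from the indecomposable part of $Q_d$ to $\bigsqcup_{e<d}Q_e$, has constructible graph.

For (W4), note that only boundedly many $j$ matter, and that every sum of images is a sum of at most $d$ of them. So all the conditions involved are first-order in matrix entries.

**Lemma 3.2.** *Suppose $\mu(d)/d$ is not bounded above, and let $n\ge1$. There are an indecomposable $A_\Omega$-module $M$ and $n+1$ derivations $A_\Omega\to\operatorname{End}_\Omega(M)$ with linearly independent classes, each admissible for $(W(M),W')$ for every Galois conjugate $W'$ of $W(M)$.*

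*Proof.* **Step 1: a large family with constant $W$.** Take the least $d$ with $\mu(d)>nd$. The decomposable classes in $Q_d$ are covered by the images of $Q_e\times Q_{d-e}$ for $0<e<d$, so they form a set of dimension at most $nd$. The indecomposable classes therefore form a set of dimension greater than $nd$. The target in (W4) has dimension at most $n(d-1)$. Hence some fibre, say over $[W]$, has dimension at least $n+1$.

Realize $W$ as a fixed module structure on a fixed subspace of $\Omega^d$. Let $Z$ be the set of $\rho\in R_d$ such that $M_\rho$ is indecomposable and $W(M_\rho)$ is this subspace with this module structure. Then $Z$ is constructible and $\dim q(Z)\ge n+1$.

Put
$$\mathfrak h=\{\phi\in\operatorname{End}_\Omega(\Omega^d):\ \phi W\subseteq W,\ \phi|_W\in\operatorname{End}_{A_\Omega}(W)\}.$$
The unit group of this algebra acts on $Z$. By (W3), its orbits are the fibres of $q|_Z$, and the stabilizer of $\rho$ is $\operatorname{Aut}(M_\rho)$.

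Partition $Z$ into the invariant constructible sets $Z_c$ on which $\dim\operatorname{End}(M_\rho)=c$. For some $c$ we have $\dim q(Z_c)\ge n+1$, and so
$$\dim Z_c\ge n+1+\dim\mathfrak h-c.\tag{3.1}$$
The module $W$ has finitely many conjugates $W'$. Choose an irreducible, reduced, locally closed subvariety $Z'$ of $R_d$, contained in $Z_c$ and of the same dimension, on which each $\dim\operatorname{Hom}(M_\rho,W')$ is constant. Fix $\rho_0\in Z'$ and put $M=M_{\rho_0}$.

**Step 2: independent classes.** A tangent vector to $Z'$ at $\rho_0$ is a derivation $\delta$. It satisfies $\delta(a)W=0$, because the action on $W$ is constant.

The inner derivation $a\mapsto a\phi-\phi a$ vanishes on $W$ exactly when $\phi|_W:W\to M$ is a homomorphism. By (W2), this means $\phi\in\mathfrak h$. So the inner derivations vanishing on $W$ form a space of dimension $\dim\mathfrak h-c$. By (3.1), the map $T_{\rho_0}Z'\to\operatorname{Ext}^1(M,M)$ has rank at least $n+1$.

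**Step 3: admissibility.** Let $\delta$ be a tangent vector, and let $g\in\operatorname{Hom}(M,W')$. The spaces $\operatorname{Hom}(M_\rho,W')$ are the kernels of a matrix of constant rank on $Z'$, so they form a vector bundle. Extend $g$ to a local section $g_\rho$, and let $\dot g$ be its derivative along $\delta$. Differentiating $g_\rho\,\rho(a)=a\,g_\rho$ gives $g\delta(a)=a\dot g-\dot ga$.

The inclusion $W\to M_\rho$ is radical for every $\rho\in Z'$. Hence $\rho\mapsto g_\rho|_W$ takes values in the fixed linear space of radical homomorphisms $W\to W'$. Since $Z'$ is reduced, the derivative $\dot g|_W$ lies in that space too. ∎

### 3.3. Descent

**Proposition 3.3.** *If $\mu(d)/d$ is not bounded above, then $A$ has a strong $n$-frame for every $n\ge1$.*

*Proof.* Take $M$ from Lemma 3.2, of dimension $d$. It is defined over a finite extension of $k$. Restricting scalars shows that $M$ is a summand of $N_\Omega$ for some indecomposable $A$-module $N$.

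Let $E,J,D$ be as in Definition 2.1, and let $t$ be the degree over $k$ of the centre of $D$. Since $k$ is perfect, $J_\Omega$ is the radical of $\operatorname{End}(N_\Omega)$. Moreover $D_\Omega$ is a product of $t$ matrix algebras of the same size $b$, permuted transitively by the Galois group. Therefore
$$N_\Omega=M_1^b\oplus\dots\oplus M_t^b,$$
where the $M_j$ represent the isomorphism classes of conjugates of $M$.

Put $\widetilde W=\bigoplus_jW(M_j)^b$. By (W3), all $\ell(M_j)$ equal $\ell(M)$. So $\widetilde W$ is the sum of the images of all radical maps $M'\to N_\Omega$ with $M'\in\mathcal I_d$ and $\ell(M')=\ell(M)$. It is thus Galois-stable and contains $J_\Omega N_\Omega$. It is proper by (W1). Hence $\widetilde W=W_\Omega$ for a proper submodule $W\supseteq JN$ of $N$.

Let $V\subseteq\operatorname{Ext}^1_A(N,N)$ be the space of classes that satisfy (F1) and have a representative admissible for $(W,W)$. These conditions are linear. Homomorphisms, derivations and radicals all commute with extension to $\Omega$. So $V_\Omega$ is the space defined in the same way for $(N_\Omega,\widetilde W)$.

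Fix $j$, and conjugate the derivations of Lemma 3.2 to $M_j$. Let each act diagonally on $M_j^b$ and as zero on the other summands. Checking Definition 2.4 on each block of a map $N_\Omega\to\widetilde W$ shows that these derivations are admissible for $(\widetilde W,\widetilde W)$.

Their classes satisfy (F2), so $J_\Omega$ kills them on both sides. They also commute with the $b\times b$ matrices over $\Omega$ acting on each isotypic component. These matrices and $J_\Omega$ span $\operatorname{End}(N_\Omega)$, so the classes lie in $V_\Omega$. Varying $j$ gives $\dim_kV\ge t(n+1)$.

The space $V$ lies in the $D$-bimodule of classes killed by $J$ on both sides. By the dimension bound, it contains $\xi_0,\dots,\xi_n$ linearly independent over the centre of $D$.

These are independent over $D$. Otherwise take a relation $\sum_i d_i\xi_i=0$ with the fewest nonzero coefficients, one of them equal to $1$. By (F1), $\sum_i(d'd_i-d_id')\xi_i=0$ for every $d'\in D$. This relation is shorter, so all $d_i$ are central, a contradiction. Thus (F3) holds, and the frame is strong. ∎

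## 4. Frames over infinite fields

This section is needed only for imperfect fields. Steps 1 and 2 below adapt the rank estimates of [CCWX, §§2–3]. Step 4 deals with the fact that the radical of an endomorphism ring can grow under every specialization.

A *trace form* on an algebra is a linear form $\lambda$ with $\lambda(ff')=\lambda(f'f)$. A finite-dimensional algebra is *symmetric* if it has a trace form for which the pairing $\lambda(ff')$ is nondegenerate. A finite-dimensional division algebra has a nonzero trace form: compose the reduced trace with a nonzero linear form on the centre. Any such form is nondegenerate.

**Proposition 4.1.** *If $k$ is infinite and $A$ is wild, then $A$ has an $n$-frame for every $n\ge1$.*

*Proof.* Let $L=k(t_1,\dots,t_m)$, and let $M$ be a finite-dimensional $A_L$-module with matrix representation $\rho$. For $\partial\in\operatorname{Der}_k(L)$, the derivation $a\mapsto\partial(\rho(a))$, for $a\in A$, defines a class
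$$\kappa_M(\partial)\in\operatorname{Ext}^1_{A_L}(M,M).$$
For a homomorphism $f:M\to M'$, differentiating $f\rho(a)=\rho'(a)f$ gives
$$f\,\kappa_M(\partial)=\kappa_{M'}(\partial)\,f.\tag{4.1}$$
Let $\Delta(M)$ be the rank of the $L$-linear map $\kappa_M$. It is an isomorphism invariant, and $\Delta(M\oplus M')\le\Delta(M)+\Delta(M')$.

**Step 1: $\Delta(M)>n\dim_LM$ for some $L$ and $M$.** The bimodule $T$ is free over $k\langle x,y\rangle$, say of rank $r'$. Take $s>nr'$ and $m=2s^2$. Let $x,y$ act on $L^s$ by the generic matrices with entries $t_1,\dots,t_m$, and put $M=T\otimes_{k\langle x,y\rangle}L^s$.

The matrices of $M$ are polynomial in the $t_i$. At $p\in k^m$ they specialize to those of $T\otimes U_p$, where $U_p$ is the $k\langle x,y\rangle$-module given by $p$. For $p$ in a nonempty open set, $U_p$ is absolutely simple.

For such $p$, the directional derivatives give a map $k^m\to\operatorname{Ext}^1(U_p,U_p)$. Its kernel consists of the inner derivations, so its rank is at least $s^2$. A nonsplit self-extension of $U_p$ stays nonsplit over $K$. Its middle term then has length two and is indecomposable, so its image under $T\otimes-$ is indecomposable. Thus $T\otimes-$ is injective on $\operatorname{Ext}^1(U_p,U_p)$.

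Hence the partial derivatives of $\rho$ at $p$ span a space of dimension at least $s^2$ modulo inner derivations. This dimension is a difference of two matrix ranks, so it equals $\Delta(M)$ for general $p\in k^m$. We obtain $\Delta(M)\ge s^2>nr's=n\dim_LM$.

**Step 2: a frame over $L$.** Replace $M$ by an $A_L$-module of least dimension with $\Delta(M)>n\dim_LM$. It is indecomposable. Let $\mathfrak r$ be the radical of $\operatorname{End}(M)$, let $\Theta=\operatorname{End}(M)/\mathfrak r$, and put $M'=\mathfrak rM\ne M$. For $V=\kappa_M(\ker\kappa_{M'})$, minimality gives
$$\dim_LV\ge\Delta(M)-\Delta(M')>n\dim_L(M/M')\ge n\dim_L\Theta .$$
By (4.1), the elements of $V$ satisfy (F1) and (F2) for the pair $(M,M')$. They are therefore killed by $\mathfrak r$. By the inequality, $n+1$ of them are independent over $\Theta$. These form an $n$-frame over $A_L$.

**Step 3: specialization.** Choose the following data:

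* a basis of $M$ extending one of $M'$;
* a basis of $\operatorname{End}(M)$ extending one of $\mathfrak r=\operatorname{Hom}(M,M')$, together with its structure constants;
* derivations representing the classes of the frame;
* a nonzero trace form on $\Theta$.

The two Hom spaces are kernels of matrices over $L$. On basis elements, (F1) and (F2) say that finitely many derivations are inner, and each such statement is witnessed by a matrix. Condition (F3) and nondegeneracy of the trace form are rank conditions. Since $k$ is infinite, there is $p\in k^m$ at which all these entries are defined and all these matrices keep their ranks.

Evaluation at $p$ gives $A$-modules $W_0\subset M_0$ and classes $\zeta_0,\dots,\zeta_n\in\operatorname{Ext}^1_A(M_0,M_0)$ with these properties:

* **(a)** $W_0$ is stable under $\operatorname{End}(M_0)$. The quotient of $\operatorname{End}(M_0)$ by the ideal $I_0=\operatorname{Hom}(M_0,W_0)$ is a nonzero symmetric algebra.
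* **(b)** The $\zeta_i$ satisfy (F1) and (F2) for $(M_0,W_0)$.
* **(c)** If $\sum_i f_i\zeta_i=0$, then all $f_i\in I_0$.

Choose a primitive idempotent $e\in\operatorname{End}(M_0)$ outside $I_0$. Put $N=eM_0$ and $W_1=eW_0=N\cap W_0$. The $\zeta_i$ commute with $e$. Replace them by their components in $\operatorname{Ext}^1(N,N)$. A corner $e\Lambda e$ of a symmetric algebra $\Lambda$ is symmetric, so (a)–(c) hold for $(N,W_1)$ and $I=\operatorname{Hom}(N,W_1)$. Now $N$ is indecomposable.

**Step 4: multiplication by a socle element.** Let $E,J,D$ belong to $N$. Then $I\subseteq J$, possibly strictly. Let $\lambda$ be a nondegenerate trace form on $E/I$ and $\lambda'$ a nonzero trace form on $D$, both viewed as forms on $E$. There is $c\in E$ with $\lambda(cf)=\lambda'(f)$ for all $f\in E$. Nondegeneracy gives
$$c\notin I,\qquad cf-fc\in I\quad(f\in E),\qquad cJ+Jc\subseteq I .$$

Put $W=W_1+JN$ and $\xi_i=c\zeta_i=\zeta_ic$. We have $cW\subseteq W_1$ and $cN\not\subseteq W_1$, so $W\ne N$. We check the three axioms.

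* (F1) holds because $c$ is central modulo $I$, and $I$ kills each $\zeta_i$.
* For (F2), $\xi_iu=\zeta_icu=0$ because $cW\subseteq W_1$. If $g:N\to W$, then $ug\in J$, so $gc$ has image in $W_1$. Hence $g\xi_i=gc\,\zeta_i=0$ by (b).
* For (F3), suppose $\sum_i f_i\xi_i=0$. Then $f_ic\in I$ by (c). Since $c\notin I$, no $f_i$ is a unit. ∎

## 5. Proofs of the main results

### Proof of Theorem B

Every field is perfect or infinite. So $A$ has an $n$-frame, by Lemma 3.1 and Proposition 3.3 or by Proposition 4.1. Apply Proposition 2.3. ∎

### Proof of Theorem A

Lemma 3.1, applied to $A$ and to $A_\Omega$, gives $1\Rightarrow3$ and $2\Rightarrow3$.

Assume 4. Then $F$ is fully faithful modulo the ideal $[C]$, which is nilpotent on the image of $F$. So $F$ preserves indecomposability and reflects isomorphism classes. This gives $4\Rightarrow1$.

It remains to prove $3\Rightarrow4$. The implication $3\Rightarrow2$ then follows by applying $3\Rightarrow4\Rightarrow1$ to $A_\Omega$.

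Take a strong $3$-frame from Proposition 3.3. Since $k$ is perfect, Wedderburn's principal theorem lets us regard $D$ as a subalgebra of $E$, and $D\otimes_kD^{\mathrm{op}}$ is semisimple. So the surjection from derivations onto $\operatorname{Ext}^1_A(N,N)$ splits as a map of $D$-bimodules. By (F1), each $\xi_i$ therefore has a representative $\delta_i$ whose values commute with $D$.

For $X\in\mathcal R_3(D)$, put $x_0=1$ and $\Phi X=(X\otimes_DN)^2$, with
$$a(v,v')=\Big(av+\sum_{i=0}^3(x_i\otimes\delta_i(a))v',\ av'\Big).$$
Then $\Phi$ is a functor, $\Phi X$ realizes $M_X$, and $\Phi f$ restricts to $f$ on $X$. Proposition 2.3 gives
$$\operatorname{Hom}_A(\Phi X,\Phi Y)=\Phi\operatorname{Hom}(X,Y)\oplus[C](\Phi X,\Phi Y).$$
Lemma 2.5 shows that $C$ is indecomposable and provides $m$.

Let $K=k(\omega)$ be a maximal subfield of $D$, and put $S=K\langle x,y\rangle$. For an $S$-module $X$, define
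$$\Psi X=(X\otimes_KD;\ x\otimes1,\ y\otimes1,\ \omega\otimes1)\in\mathcal R_3(D).$$
In $K$-bases of $X$ and $Y$, a morphism $\Psi X\to\Psi Y$ is a matrix over $D$ whose entries commute with $\omega$. Since $K$ is its own centralizer, these entries lie in $K$. Hence $\Psi$ is fully faithful.

Finally put $F=\Phi\Psi$, so that $FX=(X\otimes_KN)^2$ as a vector space. This functor is exact and commutes with direct sums. It is therefore $T\otimes_S-$ for $T=F(S)$, which is free of rank $2\dim_KN$. This proves 4. ∎

### Proof of Theorem C

We reduce a word problem, following Baur [Ba]. Let $\Pi$ be a finitely presented group, given by a finite monoid presentation on $n$ generators. Apply Theorem B with this $n$.

A homomorphism from $C$ is specified by the images of a basis, subject to finitely many linear equations. So there is a positive primitive formula $\theta(v_0,\dots,v_n)$ saying that some homomorphism from $C$ sends each $c_i$ to $v_i$.

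Let $\psi$ be the first-order sentence saying:

> On the set $X=\{v:\exists v_1\dots\exists v_n\,\theta(v,v_1,\dots,v_n)\}$, the formula $\theta$ defines $n$ functions $x_i:X\to X$, and these satisfy the relations of $\Pi$.

For a word $w$, let $\psi_w$ say that if $\psi$ holds, then $w(x_1,\dots,x_n)$ is the identity on $X$. The sentence $\psi_w$ is computable from $w$.

In any module satisfying $\psi$, the set $X$ is a $k$-linear representation of $\Pi$, because $\theta$ defines a $k$-subspace. Conversely, by Theorem B(2), every $D$-linear representation $X$ of $\Pi$ occurs in this way in $M_X$.

Using the regular representation, we see that $\psi_w$ holds in all $A$-modules if and only if $w=1$ in $\Pi$. By the Novikov–Boone theorem, this is undecidable for a suitable $\Pi$.

Next, $\psi_w$ holds in all finite-dimensional $A$-modules if and only if $w$ is trivial in every finite quotient of $\Pi$. For "only if", use the regular representations of the finite quotients. For "if", use Mal'cev's theorem that finitely generated linear groups are residually finite. By Slobodskoi's theorem [Sl] (see also [BW, §2]), there is a finitely presented $\Pi$ for which no algorithm decides whether a word is trivial in every finite quotient. ∎

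### Proof of Corollary D

**Part 1.** Take $F$ as constructed in the proof of Theorem A, and let $X$ be the injective envelope of ${}_SS$. Every nonzero left ideal of $S$ contains $Sxa\oplus Sya$ for some $a\ne0$. So $X$ has no uniform submodule, and hence no indecomposable summand.

A module $M$ is pure-injective if and only if every summation map $M^{(I)}\to M$ extends to $M^I$ [JL, Theorem 7.1]. The functor $F$ commutes with direct sums and products, so $FX$ is pure-injective.

The surjection $\operatorname{End}(FX)\to\operatorname{End}(X)$ has nilpotent kernel. It therefore sends primitive idempotents to primitive idempotents. As $\operatorname{End}(X)$ has none, the nonzero module $FX$ has no indecomposable summand.

**Part 2.** By Theorem A, $A$ is finitely controlled wild. Eckert [Ec, Theorem 29] proves that such an algebra is not even of weakly amenable representation type. Ringel [R3, Proposition 1] proves that, for a controlled wild algebra, every projective variety occurs as an Auslander variety. ∎
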